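\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\Fresh}{\mathsf{Fresh}}
\newcommand{\Follow}{\mathsf{Follow}}
\newcommand{\ask}{\alpha_{\mathrm{sk}}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\poly}{poly}

\begin{document}
\title{A Dichotomy for Constraint Satisfaction in Data Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the $(\gamma,\beta)$-gap problem for a family $\F$ of predicates, the input is a stream of constraints on $n$ variables, and the goal is to decide whether the best assignment satisfies at least a $\gamma$ fraction or at most a $\beta$ fraction of them. Chou, Golovnev, Sudan, and Velusamy (FOCS 2021) proved a dichotomy between polylogarithmic and $\Omega(\sqrt n)$ space for \emph{sketching} algorithms. They left open whether such a dichotomy holds for general streaming algorithms, which may use the order of the stream.

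In this work, we prove that it does. For every $\F$ and every $\beta<\gamma$, either the $(\gamma,\beta)$-gap problem has a one-pass algorithm with $O(\log n)$ bits of space, or the $(\gamma-\eps,\beta+\eps)$-gap problem requires $\Omega(\sqrt n)$ bits for every small $\eps>0$. The algorithm samples a constraint and then recursively samples later occurrences of its variables, building on the truly perfect samplers of Jayaram, Woodruff, and Zhou. We give two applications. For symmetric Boolean predicates, streaming and sketching have the same approximation threshold; in particular, the streaming threshold of Max-3AND is exactly $2/9$. In general the thresholds differ: we exhibit a family that is approximation resistant for sketches but has a nontrivial streaming approximation in $O(\log n)$ space.
\end{abstract}

\section{Introduction}
Constraint satisfaction problems (CSPs) such as Max-Cut, Max-DiCut, and Max-$k$SAT are a standard testing ground for the streaming model. A CSP is specified by a family $\F$ of predicates $f:[q]^k\to\{0,1\}$. A \emph{constraint} applies a predicate from $\F$ to $k$ distinct variables out of $n$. An instance $\Psi$ is a sequence of $m\le\poly(n)$ constraints, with repetitions allowed, and $\val(\Psi)$ is the largest fraction of them that one assignment satisfies. A streaming algorithm reads the sequence once, in an adversarial order.

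\begin{definition}[Gap problem and approximation]
Let $0\le\beta<\gamma\le1$. An algorithm solves the \emph{$(\gamma,\beta)$-gap problem} if it distinguishes $\val(\Psi)\ge\gamma$ from $\val(\Psi)\le\beta$ with probability at least $2/3$. It is an \emph{$\alpha$-approximation} if its output lies in $[\alpha\val(\Psi),\val(\Psi)]$ with probability at least $2/3$.
\end{definition}

Kapralov, Khanna, and Sudan~\cite{KKS15} showed that beating the trivial ratio $1/2$ for Max-Cut takes roughly $\sqrt n$ space, and Kapralov and Krachun~\cite{KK19} raised the bound to $\Omega(n)$. In contrast, Guruswami, Velingker, and Velusamy~\cite{GVV17} found a nontrivial approximation for Max-DiCut in logarithmic space. Chou, Golovnev, and Velusamy~\cite{CGV20} then showed that every Boolean predicate of arity two has a sharp threshold, at which the space jumps from $O(\log n)$ to $\Omega(\sqrt n)$. For Max-DiCut this threshold is $4/9$.

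\paragraph{Streaming Versus Sketching.}
Chou, Golovnev, Sudan, and Velusamy~\cite{CGSV21,CGSV24} established such a threshold for every finite CSP, but their lower bound covers only \emph{sketching} algorithms. These are algorithms whose summaries of two streams can be combined into a summary of the concatenation. They obtained lower bounds for general streaming algorithms under an additional hypothesis, the existence of a ``padded one-wise pair'' of distributions. Whether the dichotomy extends to all streaming algorithms was left open; see also the surveys~\cite{Sud22,Sin25}.

The question is already nontrivial for conjunctions of three literals. Boyland, Hwang, Prasad, Singer, and Velusamy~\cite{BHPSV22} computed the sketching threshold of Max-3AND to be $2/9$, and showed that padded one-wise pairs cannot give the matching streaming lower bound. More recent lower bounds~\cite{FMW25,STV26} are based on integrality gaps of the basic linear program. They do not determine what is possible below $\sqrt n$ space, as Max-DiCut shows: its linear program has ratio $1/2$, whereas its threshold is $4/9$.

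\paragraph{Counting After a Sample.}
Jayaram, Woodruff, and Zhou~\cite{JWZ21} showed that the order of an insertion-only stream can be used for exact sampling. Following an estimator of Alon, Matias, and Szegedy~\cite{AMS99}, they sample an update, count the $c$ later occurrences of the same item, and accept with probability proportional to $G(c+1)-G(c)$. The probabilities telescope. Hence an item of frequency $d$ is sampled exactly in proportion to $G(d)$, although the algorithm never learns $d$. We show that a recursive version of this sampler matches every $o(\sqrt n)$-space streaming algorithm for approximating CSPs.

\subsection{Our Contributions}
Our main result is the dichotomy for general one-pass algorithms.

\begin{theorem}\label{thm:main}
For every family $\F$ and all $0\le\beta<\gamma\le1$, at least one of the following holds.
\begin{enumerate}
\item The $(\gamma,\beta)$-gap problem has a one-pass algorithm that uses $O(\log n)$ bits of space.
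\item For every $0<\eps<(\gamma-\beta)/2$, every one-pass algorithm for the $(\gamma-\eps,\beta+\eps)$-gap problem uses $\Omega(\sqrt n)$ bits of space.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:threshold}
Every family $\F$ has a threshold $\alpha(\F)$ such that, for every $\eps>0$, an $(\alpha(\F)-\eps)$-approximation is possible in one pass with $O(\log n)$ bits, while an $(\alpha(\F)+\eps)$-approximation requires $\Omega(\sqrt n)$ bits.
\end{corollary}

The exponent $1/2$ is optimal, because $\tilde O(\sqrt n)$ space suffices to beat $4/9$ for Max-DiCut~\cite{SSSV23b}. We next compare $\alpha(\F)$ with the sketching threshold $\ask(\F)$ of~\cite{CGSV24}.

\paragraph{Symmetric Boolean Predicates.}
For $f:\{\pm1\}^k\to\{0,1\}$, let $\F_f$ consist of the predicates obtained from $f$ by negating any subset of its inputs.

\begin{theorem}\label{thm:symmetric}
If $f$ is invariant under a transitive group of permutations of its inputs, then $\alpha(\F_f)=\ask(\F_f)$. In particular, a one-pass $(2/9+\eps)$-approximation for Max-3AND requires $\Omega(\sqrt n)$ bits of space.
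\end{theorem}

Thus the ratios computed in~\cite{BHPSV22} for symmetric predicates are optimal among all streaming algorithms with $o(\sqrt n)$ space. For Max-$k$AND with odd $k$, the ratio is $2^{-(k-1)}(1-k^{-2})^{(k-1)/2}$.

\paragraph{A Separation From Sketching.}
For general families, the criterion of~\cite{CGSV24} is not the right one for streaming. New algorithms are therefore necessary for Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:separation}
There is a family $\F$ of predicates of arity two for which every instance has value at least $1/15$ and $\ask(\F)=1/15$, but $\alpha(\F)>1/15$.
\end{theorem}

\subsection{Our Techniques}
\paragraph{Forward Sampling.}
Our algorithm samples a constraint, moves to later occurrences of its variables, and repeats for a constant number of steps. It records the resulting tree of predicates, which we call a \emph{type}. The distribution of the type is the \emph{profile} of the stream. If instances of high and low value always have profiles that are far apart, then a constant number of samples solves the gap problem. Most of our work goes into the converse: a single pair of instances with close profiles implies a lower bound.

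\paragraph{Degree Reduction by Telescoping.}
To prove the converse, we replace an instance by one of bounded degree and bounded depth that has nearly the same value, and whose types are distributed exactly according to the profile. A standard degree reduction~\cite{Tre01} makes many copies of each variable and attaches each copy to a few random occurrences. However, the number of attachments that follow a given occurrence depends on the degree of the variable, which the sampler does not know. As in~\cite{JWZ21}, telescoping weights remove the unknown frequency. We draw $L+1$ occurrences with probability $\frac1L-\frac1{L+1}$, and the dependence on the degree cancels exactly (Lemma~\ref{lem:telescope}). The same weights spread the copies over many scales, which lets us bound the depth without increasing the value by much (Lemma~\ref{lem:mixing}).

\paragraph{The Lower Bound.}
We blow up the bounded instance and present its constraints in decreasing order of depth. In the analysis, we reveal the future of every variable. The revealed information only becomes coarser as the stream advances, so forgetting it never increases divergence. Given this information, the next constraint can be told apart from a random one only through correlations between two or more variables. A small memory captures little of these correlations.

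The last step uses hypercontractivity in the manner of~\cite{GKKRW08,KKS15}. Blowing up a fixed gap instance also underlies~\cite{FMW25,STV26}, and accumulating information one sample at a time is familiar from distribution testing~\cite{DGKR19}. On the algorithmic side, following the endpoints of sampled edges was used for randomly ordered CSPs in~\cite{SSSV23a}, and to separate streaming from linear sketching for other problems in~\cite{KP20}.

\subsection{Preliminaries}
We assume that $k\ge2$ and that no predicate is identically zero, so every instance has value at least $q^{-k}$. All parameters other than $n$ and $m$ are constants. For distributions $p_1,\dots,p_k$ on $[q]$, we write $f(p_1,\dots,p_k)$ for the expectation of $f$ on independent draws from them. This function is multilinear and satisfies
\begin{equation}\label{eq:lip}
|f(p_1,\dots,p_k)-f(p'_1,\dots,p'_k)|\le\sum_{j}\|p_j-p'_j\|_1.
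\end{equation}
The proof of Theorem~\ref{thm:main} uses the following form of hypercontractivity.

\begin{theorem}[{\cite[Chapter 10]{OD14}}]\label{thm:hyper}
Let $\pi$ be a finite distribution whose atoms have probability at least $\pi_{\min}$. Let $Q$ be a function of independent draws from $\pi$ that is a sum of functions of at most $d$ draws each. Then $\|Q\|_p\le(p/\pi_{\min})^{d/2}\|Q\|_2$ for all $p\ge2$.
\end{theorem}

The next two results are needed only in Section~\ref{sec:apps}.

\begin{theorem}[\cite{CGSV21}]\label{thm:cgsv-bool}
For $f:\{\pm1\}^k\to\{0,1\}$ and a distribution $D$ on $\{\pm1\}^k$, let $\gamma(D)=\E_{y\sim D}f(y)$ and $\beta(D)=\max_{p\in[0,1]}\E f(y_1z_1,\dots,y_kz_k)$, where $y\sim D$ and the $z_j$ are independent signs that equal $1$ with probability $p$. Then $\ask(\F_f)$ is the infimum of $\beta(D_N)/\gamma(D_Y)$ over pairs $D_Y,D_N$ with the same vector of means. Every smaller ratio is achieved by a linear sketch of polylogarithmic size.
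\end{theorem}

\begin{theorem}[\cite{CGSV24}]\label{thm:cgsv}
Let $D_Y,D_N$ be distributions of pairs $(f,y)\in\F\times[q]^k$ that give $(f,y_j)$ the same law for each $j$. Suppose that $\E_{D_Y}f(y)\ge\gamma$, and that $\E_{D_N}f(P_{y_1},\dots,P_{y_k})\le\beta$ for all distributions $P_1,\dots,P_q$ on $[q]$. Then for $0<\eps<(\gamma-\beta)/2$, every sketching algorithm for the $(\gamma-\eps,\beta+\eps)$-gap problem uses $\Omega(\sqrt n)$ bits.
\end{theorem}

\section{Lower Bound for Templates with Equal Type Vectors}\label{sec:lb}
In this section, we define finite objects called templates, and show that two templates with the same forward statistics generate streams that are hard to distinguish. Fix an integer $R\ge1$.

\begin{definition}[Type]
Let $\Theta_0=\emptyset$. For $\ell\in[R]$, let $\Theta_\ell$ be the set of tuples $(\ell,f,\tau_1,\dots,\tau_k)$, where $f\in\F$ and each \emph{entry} $\tau_j$ is either $\bot$ or an element of $\Theta_{\ell-1}\times[k]$. These are the \emph{types of level $\ell$}. The set $\Theta=\bigcup_\ell\Theta_\ell$ is finite.
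\end{definition}

The entry $\tau_j$ describes the next occurrence of the $j$-th variable of a constraint: it gives the type of that next constraint and the place of the variable in it.

\begin{definition}[Template]
A \emph{template} $\T$ has finitely many \emph{nodes} $b$, each with a weight $w_b>0$ and a type $\theta(b)$, whose predicate we denote by $f_b$. A \emph{port} is a pair $(b,j)$ with $j\in[k]$. A \emph{thread} is a nonempty sequence of ports $(b_1,j_1),\dots,(b_t,j_t)$ such that entry $j_i$ of $\theta(b_i)$ is $(\theta(b_{i+1}),j_{i+1})$ for $i<t$ and is $\bot$ for $i=t$. The template gives each thread $\omega$ a mass $\nu(\omega)\ge0$, so that the threads through any port $(b,j)$ have total mass $w_b$.

The \emph{type vector} of $\T$ is $W(\theta)=\sum_{b:\theta(b)=\theta}w_b$. An assignment $A$ maps each thread to a distribution on $[q]$, and
\[
\val(\T)=\max_A\frac{\sum_bw_bf_b(p_{b,1},\dots,p_{b,k})}{\sum_bw_b},
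\qquad\text{where }\ p_{b,j}=\frac1{w_b}\sum_{\omega\ni(b,j)}\nu(\omega)A(\omega).
\]
\end{definition}

Levels decrease along a thread, so a thread has at most one port on each level and there are finitely many threads.

\begin{theorem}\label{thm:lb}
Let $\T,\T'$ be templates with the same type vector and $\val(\T)>\gamma>\beta>\val(\T')$. Then every one-pass algorithm for the $(\gamma,\beta)$-gap problem uses $\Omega(\sqrt n)$ bits.
\end{theorem}

Call $(\theta(b),j)$ the \emph{class} of the port $(b,j)$. The threads whose first port has class $(\theta,j)$ are those that pass through this class without a predecessor. Their total mass is
\begin{equation}\label{eq:start}
W(\theta)-\sum_{(\theta',j')\,:\ \text{entry $j'$ of $\theta'$ is }(\theta,j)}W(\theta'),
\end{equation}
which depends only on $W$. We may therefore rescale both templates so that the total thread mass is $1$. Fix $\kappa>0$ with $\kappa w_b^{1-k}\le1/2$ for all nodes of both templates, and let $T$ be a large constant.

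\paragraph{The Planted Stream.}
Each variable $i\in[n]$ independently draws a thread $\omega_i\sim\nu$. There is one \emph{phase} for each type $\theta$ with $W(\theta)>0$, in a fixed order of non-increasing level. A phase has $Tn$ \emph{rounds}. In a round of phase $\theta$, we draw $(i_1,\dots,i_k)\in[n]^k$ uniformly. If some node $b$ of type $\theta$ has $(b,j)\in\omega_{i_j}$ for all $j$, then with probability $\kappa w_b^{1-k}$ we emit the constraint $f_b$ on $(i_1,\dots,i_k)$. Such a node is unique, and the $k$ variables are necessarily distinct.

\begin{lemma}\label{lem:planted}
For every $\eps>0$ and all sufficiently large $T$, the planted stream of $\T$ has value within $\eps$ of $\val(\T)$ with probability $1-o(1)$.
\end{lemma}
\begin{proof}
With probability $1-o(1)$, each thread $\omega$ is drawn by a $\nu(\omega)+o(1)$ fraction of the variables. Fix such a draw. For $x\in[q]^n$, let $A(\omega)$ be the empirical distribution of $x$ on the variables that drew $\omega$. Every template assignment arises in this way up to $o(1)$, on the threads of positive mass.

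A round of phase $\theta(b)$ emits a constraint at $b$ with probability $\kappa w_b+o(1)$. It emits one at $b$ that $x$ satisfies with probability $\kappa w_bf_b(p_{b,1},\dots,p_{b,k})+o(1)$. The rounds are independent. By Hoeffding's inequality, the number of emitted constraints, and the number satisfied by $x$, each deviate from their means by $\eps'Tn$ with probability at most $2\exp(-2\eps'^2Tn/|\Theta|)$. Choose $\eps'$ small compared with $\eps\kappa\sum_bw_b$, and then $T$ large enough for a union bound over the $q^n$ assignments.
\end{proof}

\paragraph{The Null Stream.}
Give each variable a current class, which initially is the class of the first port of its thread. At the end of phase $\theta$, a variable of class $(\theta,j)$ changes its class to entry $j$ of $\theta$. Thus, during phase $\theta$, a variable has class $(\theta,j)$ exactly when its thread contains a port of that class.

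In the \emph{null stream}, a round of phase $\theta$ again draws a uniform tuple. If $i_j$ has class $(\theta,j)$ for all $j$, it emits the constraint with probability $\kappa_\theta=\kappa W(\theta)^{1-k}\le1/2$. By~\eqref{eq:start}, the null stream has the same law for $\T$ and $\T'$.

\begin{lemma}\label{lem:kl}
For a deterministic algorithm with $s\ge1$ bits of memory, the KL divergence of its final state on the planted stream from its final state on the null stream is $O(s^2/n)$.
\end{lemma}
\begin{proof}
Let $S$ be the current state and $C$ the current vector of classes. We track the divergence between the planted and null laws of $(C,S)$, which is initially zero. It does not increase at the end of a phase, since $C$ is updated by a fixed map. By the chain rule and data processing, a round increases it by at most the expected divergence of the outcome of that round given $(C,S)$, with the expectation taken under the planted law. As there are $O(n)$ rounds, it suffices to bound this by $O(s^2/n^2)$.

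Fix a round of phase $\theta$ and condition on $C$. Let $V_j$ be the set of variables of class $(\theta,j)$. For $i\in V_j$, let $b_i$ be the node of type $\theta$ on $\omega_i$. The sets $V_j$ are disjoint, and the labels $b_i$ are independent with the common law $\pi(b)=w_b/W(\theta)$. On a tuple $\mathbf i\in V_1\times\dots\times V_k$, the planted stream emits with probability $\kappa_\theta\,\phi(b_{i_1},\dots,b_{i_k})$, where $\phi(b,\dots,b)=\pi(b)^{1-k}$ and $\phi$ vanishes elsewhere. On other tuples neither stream emits. Since KL divergence is at most $\chi^2$ divergence and $\kappa_\theta\le1/2$, the divergence of the round is at most
\begin{equation}\label{eq:round}
n^{-k}\sum_{\mathbf i\in V_1\times\dots\times V_k}\E\big[\phi(b_{i_1},\dots,b_{i_k})-1\mid C,S\big]^2 .
\end{equation}

The expectation of $\phi$ given any one of its arguments is $1$. Expand $\phi-1$ in a product orthonormal basis. It is then a combination of $O(1)$ terms of the form $\chi_1(b_{i_{j_1}})\cdots\chi_d(b_{i_{j_d}})$, where $d\ge2$ and each $\chi_t$ has mean $0$ and variance $1$. Fix one such term. For $\mathbf i\in V_{j_1}\times\dots\times V_{j_d}$, denote its value by $\chi_{\mathbf i}$. The functions $\chi_{\mathbf i}$ are orthonormal given $C$.

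Consider a value of $S$ that has probability $\rho$ given $C$, and set
\[
e_{\mathbf i}=\E[\chi_{\mathbf i}\mid C,S],\qquad Q=\sum_{\mathbf i}e_{\mathbf i}\chi_{\mathbf i},\qquad p=2+\ln(1/\rho).
\]
By H\"older's inequality and Theorem~\ref{thm:hyper}, with norms taken given $C$,
\[
\|Q\|_2^2=\sum_{\mathbf i}e_{\mathbf i}^2=\E[Q\mid C,S]\le\rho^{-1/p}\|Q\|_p=O(p^{d/2})\,\|Q\|_2 .
\]
Hence $n^{-d}\sum e_{\mathbf i}^2=O((p/n)^d)$. The same quantity is also $O(1)$, so it is $O(p^2/n^2)$ because $d\ge2$. Therefore~\eqref{eq:round} is $O(p^2/n^2)$. Finally, there are at most $2^s$ states, so $\Pr[\ln(1/\rho)>s+t\mid C]\le e^{-t}$ for $t\ge0$. This gives $\E p^2=O(s^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
By Lemma~\ref{lem:planted}, a correct algorithm distinguishes the two planted streams with advantage $1/3-o(1)$. The same holds for some fixing of its random bits. By Lemma~\ref{lem:kl} and Pinsker's inequality, its final state on either stream is within total variation distance $O(s/\sqrt n)$ of its final state on the common null stream. Thus $s=\Omega(\sqrt n)$.
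\end{proof}

It is enough for the type vectors to be close, since we can pad the templates.

\begin{lemma}\label{lem:pad}
For every $R$ and $\eps>0$ there is $\delta>0$ with the following property. If two templates have total node weight $1$ and their type vectors satisfy $\|W-W'\|_1\le\delta$, then they can be replaced by templates with equal type vectors, changing each value by at most $\eps$.
\end{lemma}
\begin{proof}
Choose templates $\T_1,\dots,\T_t$ of total node weight $1$ whose type vectors $W_i$ form a basis for the span of all type vectors in $\mathbb R^\Theta$. Write $W-W'=\sum a_iW_i$. Then $\sum|a_i|\le K\delta$, where $K$ depends only on the basis. Add a disjoint copy of $\T_i$, scaled by $|a_i|$, to the first template if $a_i<0$ and to the second if $a_i>0$. The type vectors are now equal, and each value has changed by at most $K\delta$.
\end{proof}

\section{Framework for Forward Sampling}\label{sec:framework}
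In this section, we define the profile of an instance and show how to sample from it in one pass. We then realize every profile by a template, which yields the dichotomy.

\subsection{Algorithmic Framework}
It is convenient to allow weights, ties, and a separate order at each variable.

\begin{definition}[Ordered instance]
An \emph{ordered instance} $\Psi$ has finitely many constraints $c$, with positive weights $w_c$ that sum to $1$, predicates $f_c$, and variables $v(c,1),\dots,v(c,k)$ that need not be distinct. The pair $(c,j)$ is an \emph{occurrence} of $v(c,j)$ of weight $w_c$. Let $d_v$ be the total weight of the occurrences of $v$. These occurrences are partitioned into \emph{groups}, and $(0,d_v]$ is partitioned into intervals, one for each group, of length equal to the weight of the group. We set
\[
\val(\Psi)=\max_{(p_v)}\sum_cw_cf_c(p_{v(c,1)},\dots,p_{v(c,k)}),
\]
where each $p_v$ is a distribution on $[q]$.
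\end{definition}

We view a stream as an ordered instance with $w_c=1/m$ and singleton groups, in which the $r$-th occurrence of $v$ \emph{from the end} has the interval $((r-1)/m,r/m]$. Thus smaller positions come later in the stream. The two definitions of value agree, by multilinearity.

Fix an integer $M\ge2$, and let $R=M^2$ and $H=\sum_{N=1}^M1/N$. The \emph{profile} $P_\Psi$ is the law of the type returned by Algorithm~\ref{alg:sampler}. All calls use independent randomness.

\begin{algorithm}[!htb]
\caption{Forward sampler for an ordered instance.}\label{alg:sampler}
\begin{algorithmic}[1]
\State Draw a constraint $c$ with probability $w_c$, and a uniform level $\ell\in[R]$.
\State \Return $(\ell,f_c,\Fresh(c,1,\ell),\dots,\Fresh(c,k,\ell))$.
\Statex
\Statex \textbf{Procedure} $\Fresh(c,j,\ell)$:
\State Draw $u$ uniformly from the interval of the group of $(c,j)$.
\State Draw $N\in[M]$ with probability $1/(NH)$.
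\State \Return $\Follow(v(c,j),u,N,\ell)$.
\Statex
\Statex \textbf{Procedure} $\Follow(v,u,N,\ell)$:
\If{$N=1$ or $\ell=1$}
\State \Return $\bot$.
\EndIf
\State Let $u'$ be the largest of $N$ independent uniform points in $(0,u)$.
\State Draw an occurrence $(c',j')$ of $v$ from the group at $u'$, in proportion to its weight.
\State $\tau_{j'}\gets\Follow(v,u',N-1,\ell-1)$, and $\tau_j\gets\Fresh(c',j,\ell-1)$ for each $j\ne j'$.
\State \Return $\big((\ell-1,f_{c'},\tau_1,\dots,\tau_k),\,j'\big)$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:stream}
For a stream $\Psi$, a one-pass algorithm with $O(\log n)$ bits can sample from $P_\Psi$ up to total variation distance $o(1)$.
\end{lemma}
\begin{proof}
Rescale so that each occurrence has an interval of length $1$. The first constraint is chosen by reservoir sampling~\cite{Vit85}. A call to $\Follow$ begins when the occurrence containing $u$ arrives, and it is given the offset $\varphi\in(0,1]$ of $u$ within that interval. The set $(0,u)$ consists of a piece of length $\varphi$ at the current occurrence and a unit interval for each later occurrence of $v$.

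The call keeps $N$ independent reservoirs. Each starts at the current occurrence with a uniform offset in $(0,\varphi)$. At the $i$-th later occurrence it moves there with probability $1/(\varphi+i)$ and draws a uniform offset in $(0,1)$. Hence it ends at a uniform point of $(0,u)$. Each reservoir runs the $k$ recursive calls for the occurrence that it holds, and restarts them when it moves. At the end we use the reservoir with the earliest occurrence, breaking ties by the largest offset. This choice does not depend on the randomness of the recursive calls.

The recursion has depth at most $R$ and branching at most $kM$, so $O(1)$ calls are active at any time. In total there are $O(m)$ random choices. Each offset is a product of at most $R$ uniform numbers, each replacement probability is $1$-Lipschitz in $\varphi$, and each tie is decided by comparing independent uniform numbers. Thus $O(\log n)$ bits of precision give total error $o(1)$.
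\end{proof}

\subsection{From Profiles to Templates}
\begin{theorem}\label{thm:template}
Every ordered instance $\Psi$ has a template $\T$ with type vector $P_\Psi$ and
\[
\val(\Psi)\le\val(\T)\le\val(\Psi)+O(H^{-1/2}),
\]
where the implied constant depends only on $k$ and $q$.
\end{theorem}

The threads of $\T$ come from random objects that we call \emph{strands}. A strand of a variable $v$ is drawn as follows.
\begin{enumerate}
\item Draw $L\ge1$ with probability $\frac1L-\frac1{L+1}$. Draw $L+1$ independent uniform points in $(0,d_v]$, and sort them as $u_0<\dots<u_L$. Draw a uniform shift $o\in\mathbb Z_R$.
\item For $1\le N\le\min(L,M)$, the strand has a \emph{visit} of index $N$. Its position is $u_N$, and its level is the number $\ell_N\in[R]$ congruent to $o+N$ modulo $R$.
\item Each visit independently draws an occurrence $(c_N,j_N)$ from the group at $u_N$, in proportion to weight. It also draws \emph{side entries} $\Fresh(c_N,j,\ell_N)$ for all $j\ne j_N$.
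\end{enumerate}
The next lemma says that the law of a strand below one of its visits does not depend on $d_v$.

\begin{lemma}\label{lem:telescope}
For $N\in[M]$, visit $N$ exists with probability $1/N$. Given that it exists, $u_N$ is uniform in $(0,d_v]$. Given also $u_N$, the points $u_0,\dots,u_{N-1}$ are distributed as $N$ sorted independent uniform points in $(0,u_N)$.
\end{lemma}
\begin{proof}
On the event $L\ge N$, the density of $u_N/d_v$ at $x\in(0,1)$ is
\[
\sum_{L\ge N}\frac{L+1}{L(L+1)}\binom LNx^N(1-x)^{L-N}
=\frac1N\sum_{L\ge N}\binom{L-1}{N-1}x^N(1-x)^{L-N}=\frac1N,
\]
since the last sum is the total mass of a negative binomial distribution. The final claim is a standard property of order statistics, and holds for each fixed $L$.
\end{proof}

An assignment to strands could try to exploit the fact that positions and levels decrease together. We show that this has little effect. Below, $\|h\|$ is the $L_2$ norm under the uniform probability measure.

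\begin{lemma}\label{lem:mixing}
Let $h:(0,d_v]\times\mathbb Z_R\to[-1,1]$ satisfy $\int h(u,\ell)\,du=0$ for every $\ell$. Then a random strand of $v$ satisfies
\[
\E\Big|\sum_{N=1}^{\min(L,M)}h(u_N,\ell_N)\Big|\le2+O(\sqrt H)\,\|h\|,
\]
with an absolute implied constant.
\end{lemma}
\begin{proof}
Rescale so that $d_v=1$. The event $L>M$ has probability $1/(M+1)$, so it contributes at most $1$. For fixed $L\le M$, let $S_L=\sum_{N=0}^Lh(u_N,o+N)$; including the term $N=0$ costs at most another $1$. Label the $L+1$ points in the order in which they were drawn. Then
\[
\E S_L^2=(L+1)\|h\|^2+L(L+1)\rho_L,\qquad\text{where }\ \rho_L=\E\big[h(x,\ell)\,h(x',\ell+J)\big].
\]
Here $x,x',\ell$ are independent and uniform, and $J$ is the difference in rank between $x'$ and $x$. Writing $y=|x-x'|$, the variable $J$ has the sign of $x'-x$, and $|J|-1$ is binomial with parameters $L-1$ and $y$. By Cauchy--Schwarz,
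\begin{equation}\label{eq:cs}
\sum_{L\le M}\frac{\E|S_L|}{L(L+1)}\le\sqrt H\Big(\sum_{L\le M}\frac{\E S_L^2}{L(L+1)^2}\Big)^{1/2}
\le\sqrt H\Big(\|h\|^2+\sum_{L\le M}\frac{\rho_L}{L+1}\Big)^{1/2}.
\end{equation}

Write $h(x,\ell)=\sum_{\zeta^R=1}h_\zeta(x)\zeta^\ell$. Each $h_\zeta$ has integral zero, and
\[
\sum_{L\le M}\frac{\rho_L}{L+1}=\sum_\zeta\iint\overline{h_\zeta(x)}\,h_\zeta(x')\,K_\zeta(x,x')\,dx\,dx'.
\]
For $x'>x$, the kernel is $K_\zeta=\sum_{L\le M}\zeta z^{L-1}/(L+1)$ with $z=1-y+y\zeta$. For $x'<x$ it is the complex conjugate of this expression. Let $a=|1-\zeta|$, so that $|z|\le1$ and $|1-z|=ya$. We split the sum into three ranges, reading $1/0$ as $\infty$.
\begin{itemize}
\item For $L\le1/a$, we have $|\zeta z^{L-1}-1|\le La$. These terms sum to within $1$ of the real number $\Lambda_\zeta=\sum_{L\le\min(M,1/a)}1/(L+1)$.
\item The terms with $1/a<L\le1/(ya)$ have total absolute value at most $1+\ln(1/y)$.
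\item For $L>1/(ya)$, all partial sums of $z^{L-1}$ have absolute value at most $2/(ya)$. By summation by parts, these terms contribute at most $2$.
\end{itemize}
Thus $|K_\zeta-\Lambda_\zeta|\le4+\ln(1/|x-x'|)$, a function that is square integrable on the unit square. The constant $\Lambda_\zeta$ contributes nothing to the double integral, because $\int h_\zeta=0$. By Cauchy--Schwarz and Parseval, $\sum_{L\le M}\rho_L/(L+1)=O(\|h\|^2)$. Substituting into~\eqref{eq:cs} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:template}]
Give visit $N$ of a strand the type $\theta_N$ with level $\ell_N$, predicate $f_{c_N}$, and the side entries that the visit drew. Its remaining entry, in place $j_N$, is $\bot$ if $N=1$ or $\ell_N=1$, and is $(\theta_{N-1},j_{N-1})$ otherwise. List the ports $((c_N,\theta_N),j_N)$ by decreasing $N$, and cut the list after each visit with $N\ge2$ and $\ell_N=1$. Each piece is a thread.

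The nodes of $\T$ are the pairs $(c,\theta)$ that occur with positive probability as the first constraint and the output of Algorithm~\ref{alg:sampler}. The weight of a node is this probability. We weight the strand distribution of $v$ by $d_v/H$, and let $\nu(\omega)$ be the weighted expected number of pieces equal to $\omega$, summed over $v$. All strands together have mass $k/H$.

Let $\mu$ be the resulting measure on strands with one marked visit. Consider an occurrence $(c,j)$ of $v$ whose group has interval $I$. By Lemma~\ref{lem:telescope}, the measure of visits at $(c,j)$ with level $\ell$, index $N$, and position in $du$ is
\[
\frac{d_v}H\cdot\frac{du}{Nd_v}\cdot\frac{w_c}{|I|}\cdot\frac1R
=w_c\cdot\frac1R\cdot\frac{du}{|I|}\cdot\frac1{NH}.
\]
This is the law of $(c,\ell,u,N)$ in Algorithm~\ref{alg:sampler}. By the same lemma, the lower visits down to the next cut have the law generated by $\Follow$. So for each $j$, the restriction $\mu_j$ of $\mu$ to visits with $j_N=j$ is a probability measure, under which the node $(c,\theta)$ has probability equal to its weight. Hence $\T$ is a template with type vector $P_\Psi$. Giving each thread the assignment of its variable shows that $\val(\T)\ge\val(\Psi)$.

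For the upper bound, fix an assignment $A$ of $\T$. Its value is $\E f_c(p_{b,1},\dots,p_{b,k})$, where $b=(c,\theta)$ is a random node. We modify the arguments in four steps, using~\eqref{eq:lip} and Jensen's inequality to bound the changes. Write $\E_j$ for expectation under $\mu_j$.

\emph{Step 1: ignoring the cuts.} For a strand, let $B$ be the value of $A$ on the piece that contains visit $1$. Under $\mu_j$ the shift $o$ is uniform, so the strand is cut with probability at most $M/R=1/M$. Replacing each $p_{b,j}$ by $\E_j[B\mid c,\theta]$ therefore changes the value by $O(1/M)$.

\emph{Step 2: ignoring the marked visit.} For a strand of $v$, let $B_N$ be the expectation of $B$ given $o$ and all visits of index at most $N$, including whether they exist. This is a martingale of probability vectors, so $\sum_N\E\|B_N-B_{N-1}\|_2^2\le1$. With $N$ the index of the marked visit, it follows that
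\begin{equation}\label{eq:mart}
\int\|B_N-B_{N-1}\|_2^2\,d\mu\le k/H.
\end{equation}
The node of visit $N$ is determined by the visits of index at most $N$, so $\E_j[B\mid c,\theta]=\E_j[B_N\mid c,\theta]$. Let $X=B_{N-1}$. By~\eqref{eq:mart}, we may use $\E_j[X\mid c,\theta]$ as the $j$-th argument at a cost of $O(H^{-1/2})$.

\emph{Step 3: averaging over the type.} Let $G$ be the group of the marked visit and $\ell$ its level. Given $(G,\ell)$, the occurrence and side entries of that visit are independent of $N$ and the lower visits, which determine both $X$ and the entry $\tau_j$. Hence $\E_j[X\mid c,\theta]$ is a function of $(G,\ell,\tau_j)$ alone. In Algorithm~\ref{alg:sampler}, the entries $\tau_1,\dots,\tau_k$ are independent given $(c,\ell)$. By multilinearity, we can average over them and replace the $j$-th argument by $\E_\mu[X\mid G,\ell]$, where $G$ is the group of $(c,j)$. This does not change the value. Using~\eqref{eq:mart} again, we replace it by
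\[
g(G,\ell)=\E_\mu[B_N\mid G,\ell]=\E_\mu[B\mid G,\ell]
\]
at a cost of $O(H^{-1/2})$.

\emph{Step 4: averaging over the groups.} Regard $g$ as a function of a position of $v$ and a level, and let $p_v(\ell)$ be its average over positions. Fix $\sigma\in[q]$, and let $h$ be coordinate $\sigma$ of $g-p_v$. By Lemma~\ref{lem:telescope}, the visits of a strand have intensity $H$ times the uniform measure on positions and levels. Therefore
\[
H\|h\|^2=H\langle g_\sigma,h\rangle=\E\Big[B_\sigma\sum_Nh(u_N,\ell_N)\Big]\le2+O(\sqrt H)\,\|h\|
\]
by Lemma~\ref{lem:mixing}, where $g_\sigma$ and $B_\sigma$ denote coordinates. So $\|h\|=O(H^{-1/2})$. Since $\sum_vd_v=k$, replacing $g(G,\ell)$ by $p_v(\ell)$ costs $O(H^{-1/2})$.

We are left with $\E_\ell\sum_cw_cf_c(p_{v(c,1)}(\ell),\dots,p_{v(c,k)}(\ell))$. For each $\ell$, the inner sum is at most $\val(\Psi)$.
\end{proof}

\subsection{Proof of the Dichotomy}
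\begin{theorem}\label{thm:structure}
For every $\F$ and $\eps>0$ there are $M$ and $\delta>0$ such that the following holds whenever $\gamma-\beta>2\eps$. If ordered instances $\Psi,\Psi'$ satisfy $\val(\Psi)\ge\gamma$, $\val(\Psi')\le\beta$, and $\|P_\Psi-P_{\Psi'}\|_1\le\delta$, then the $(\gamma-\eps,\beta+\eps)$-gap problem requires $\Omega(\sqrt n)$ bits in one pass.
\end{theorem}
\begin{proof}
Choose $M$ so that the error in Theorem~\ref{thm:template} is at most $\eps/3$. Take $\delta$ from Lemma~\ref{lem:pad} with $R=M^2$ and error $\eps/3$. These two results give templates with equal type vectors, one of value greater than $\gamma-\eps$ and one of value less than $\beta+\eps$. Apply Theorem~\ref{thm:lb}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the second alternative fails for some $\eps$, and take $M$ and $\delta$ from Theorem~\ref{thm:structure}. Let $Y$ be the set of profiles of streams of value at least $\gamma$. Then every stream of value at most $\beta$ has a profile at $L_1$ distance at least $\delta$ from $Y$.

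Run $O(|\Theta|/\delta^2)$ independent copies of the sampler of Lemma~\ref{lem:stream}. With probability at least $2/3$, the empirical distribution of the types is within $\delta/3$ of $P_\Psi$. Accept exactly when it is within $\delta/3$ of $Y$. There are only $O(1)$ possible empirical distributions, so this rule is a fixed finite table.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
Let $\alpha(\F)$ be the supremum of the ratios achievable with $O(\log n)$ bits. Suppose that some ratio $\alpha'>\alpha(\F)$ has no $\Omega(\sqrt n)$ lower bound. If $\beta<\alpha'\gamma$, then an $\alpha'$-approximation solves the $(\gamma-\eps,\beta+\eps)$-gap problem for small $\eps$. By Theorem~\ref{thm:main}, each such $(\gamma,\beta)$-gap problem is solvable with $O(\log n)$ bits.

For small $\eta>0$, run these algorithms for all multiples $\gamma\le1$ of $\eta$ with $\beta=\alpha'\gamma-\eta\ge0$, amplifying their success probabilities. Output the largest $\beta$ whose algorithm accepts, or $0$ if there is none. The output lies between $\alpha'\val(\Psi)-2\eta$ and $\val(\Psi)$. Since $\val(\Psi)\ge q^{-k}$, a small enough $\eta$ gives a ratio above $\alpha(\F)$, a contradiction.
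\end{proof}

\section{Applications}\label{sec:apps}
In this section, we compare streaming with sketching. We first use Theorem~\ref{thm:structure} to transfer sketching lower bounds to streams, and then give a family for which no such transfer is possible.

\subsection{Symmetric Boolean Predicates}
We use the notation of Theorem~\ref{thm:cgsv-bool}. In the instances below, the occurrences of each variable form runs of alternating sign whose lengths grow geometrically. The number of runs is chosen so that the later runs reveal nothing about whether a given literal is true, beyond its overall bias.

\begin{lemma}\label{lem:runs}
Let $D_Y,D_N$ be distributions on $\{\pm1\}^k$ under which all coordinates have the same mean $\bar y$. If $\gamma(D_Y)>\gamma>\beta>\beta(D_N)$, then the $(\gamma,\beta)$-gap problem for $\F_f$ requires $\Omega(\sqrt n)$ bits in one pass.
\end{lemma}
\begin{proof}
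By mixing a small amount of a common distribution into $D_Y$ and $D_N$, we may assume that $0<|\bar y|<1$. Let $\eta$ be the sign of $\bar y$, let $\lambda=(1+|\bar y|)/(1-|\bar y|)$, and let $K$ be a large integer. Define positive numbers $t_1,\dots,t_K$ and $a_1,\dots,a_K$ by the telescoping conditions
\begin{equation}\label{eq:runs}
t_r+t_{r-2}+t_{r-4}+\dots=\lambda^r,\qquad a_r+a_{r+2}+a_{r+4}+\dots=\lambda^{-r}\qquad(r\in[K]),
\end{equation}
where the sums range over indices in $[K]$. The variables are the pairs $(x,i)\in\{\pm1\}\times[K]$. Variable $(x,i)$ has groups $r=1,\dots,\min(i,K-1)$, in increasing order of position.

Let $Q$ be the distribution on groups $(x,i,r)$ that is proportional to $a_it_r$. Associate with a group the \emph{truth value} $y=\eta(-1)^{i-r}$ and the \emph{sign} $\xi=xy$. By~\eqref{eq:runs}, for each $r$ the events $y=\eta$ and $y=-\eta$ have masses in the ratio $\lambda:1$. Also, $\xi$ is uniform given $(i,r)$. So under $Q$, the truth value has mean $\bar y$ and is independent of $(r,\xi)$.

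For $D\in\{D_Y,D_N\}$, we define an ordered instance $\Psi_D$. Draw $(y_1,\dots,y_k)\sim D$. For each $j$, independently draw a group from $Q$ conditioned on having truth value $y_j$. The constraint applies $f$ to the $k$ corresponding variables with signs $\xi_1,\dots,\xi_k$, and its $j$-th occurrence belongs to the $j$-th group. Every outcome is a constraint, weighted by its probability. Each of the $k$ groups has marginal law $Q$, so a group has weight $kQ(x,i,r)$, divided equally among the $k$ places.

We claim that the profile of $\Psi_D$ does not depend on $D$. Consider a position in a group with data $(r,\xi)$. The groups at or below it have lengths proportional to $t_1,\dots,t_r$ and alternating signs, whatever the variable is. When $\Follow$ draws an occurrence from one of these groups, its place $j'$ is uniform. The data of the other $k-1$ groups of that constraint are independent draws from the law of $(r,\xi)$ under $Q$, because this law is unaffected by conditioning on truth values. By induction on $\ell$, the law of $\Follow(v,u,N,\ell)$ depends only on $N$, $\ell$, the data $(r,\xi)$, and the relative location of $u$ in its interval. The $k$ data pairs of the first constraint are likewise independent draws from a fixed law. This proves the claim, for every $M$.

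Setting variable $(x,i)$ to $x$ makes every literal equal to its truth value, so $\val(\Psi_{D_Y})\ge\gamma(D_Y)$. For $\Psi_{D_N}$, note from~\eqref{eq:runs} that for $2\le i\le K-2$, the probability of $i$ given $y=\eta$ is proportional to $a_i\lambda^i=1-\lambda^{-2}$. Given $y=-\eta$, it is proportional to $a_i\lambda^{i-1}$, which is also constant. In both cases the three other values of $i$ have total probability $O(1/K)$. Thus, given either truth value, the variable $(x,i)$ is within $O(1/K)$ of uniform in total variation distance.

Fix any assignment of distributions to the variables. Given $(y_1,\dots,y_k)$, the $j$-th literal equals $y_jz_j$, where $z_j$ is $x_j$ times an independent draw from the distribution assigned to $(x_j,i_j)$. The $z_j$ are independent, and each is within $O(1/K)$ of one fixed law. Hence $\val(\Psi_{D_N})\le\beta(D_N)+O(1/K)$. For large $K$, Theorem~\ref{thm:structure} applies with a small enough $\eps$.
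\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:symmetric}]
A sketch is a streaming algorithm, so Theorem~\ref{thm:cgsv-bool} and Corollary~\ref{cor:threshold} give $\alpha(\F_f)\ge\ask(\F_f)$. Conversely, let $D_Y,D_N$ have the same vector of means, and average both over the transitive group. This makes all coordinate means equal and preserves $\gamma(D_Y)$. It does not increase $\beta(D_N)$, which is convex and invariant. Lemma~\ref{lem:runs} gives $\alpha(\F_f)\le\beta(D_N)/\gamma(D_Y)$, and we take the infimum.

For Max-3AND, let $D_Y$ give probability $2/3$ to $(1,1,1)$ and $1/3$ to $(-1,-1,-1)$, and let $D_N$ be uniform on the vectors with exactly two ones~\cite{BHPSV22}. All means are $1/3$, while $\gamma(D_Y)=2/3$ and $\beta(D_N)=\max_pp^2(1-p)=4/27$. The ratio is $2/9$.
\end{proof}

\subsection{Separating Streaming From Sketching}
Let the alphabet be the disjoint union of a set $U$ of size $31$ and a set $Z$ of size $15$. For $a\ne b$ in $U$, $a'\ne b'$ in $U$, and $z\in Z$, the family $\F$ contains the predicate that accepts exactly the three pairs $(a,a')$, $(b,b')$, and $(z,z)$.

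\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Assigning the most frequent $z$ to all variables shows that every instance has value at least $1/15$.

\emph{Sketching.} Choose $a,b,a',b',z$ uniformly. Let $D_Y$ attach to the predicate a uniform element of $\{(a,a'),(b,b')\}$, and let $D_N$ attach a uniform element of $\{(a,b'),(b,a')\}$. The marginals agree, and $D_Y$ always satisfies its predicate. Fix distributions $(P_\sigma)$ as in Theorem~\ref{thm:cgsv}, and let $x=\E_{a\in U}P_a(U)$. By symmetry, their value under $D_N$ is
\[
\E\big[P_a(a)P_{b'}(a')+P_a(b)P_{b'}(b')+P_a(z)P_{b'}(z)\big]\le\frac{x^2}{30}+\frac{x^2}{30}+\frac{(1-x)^2}{15}\le\frac1{15},
\]
where we used that $(a,b)$, $(a',b')$, and $z$ are independent. Theorem~\ref{thm:cgsv} gives $\ask(\F)=1/15$.

\emph{Streaming.} The \emph{list} of an occurrence is the set of three values that the accepted pairs give to its variable. Consider the following test, which uses $O(1)$ reservoirs. Sample a uniform constraint $c$. For each of its two variables, sample $300$ independent uniform occurrences from among those at or after $c$. A value \emph{survives} if it is in all $300$ lists. Accept if both values of some accepted pair of $c$ survive.

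Suppose that $\val(\Psi)\ge1-\eps_0$, where $\eps_0=10^{-9}$. Fix an optimal assignment, and call an occurrence \emph{bad} if its constraint is violated. Let $b_{v,r}$ be the number of bad occurrences among the last $r$ occurrences of $v$. Hardy's inequality gives $\sum_{v,r}(b_{v,r}/r)^2\le4\cdot2\eps_0m$. There are $2m$ pairs $(v,r)$, so the average of $b_{v,r}/r$ is at most $2\sqrt{\eps_0}$. The test accepts if $c$ is satisfied and none of the $600$ samples is bad. Hence it rejects with probability at most $\eps_0+1200\sqrt{\eps_0}<0.05$.

Now suppose that the test accepts with probability at least $0.9$. Consider the $r$-th occurrence from the end of a variable with $d$ occurrences. Call it \emph{late} if $r\le d/10$. Call a value \emph{popular} there if it is missing from at most $r/50$ of the last $r$ lists. At most $m/5$ constraints have a late occurrence, and an unpopular value survives with probability at most $(49/50)^{300}\le e^{-6}$. Thus at least a $0.9-0.2-6e^{-6}>2/3$ fraction of the constraints have no late occurrence and have an accepted pair of popular values.

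Let $r_0=\lfloor d/10\rfloor+1$. A value that is popular at an occurrence that is not late is missing from at most $d/50<r_0/5$ of the last $r_0$ lists. Since lists have size three and $4\cdot\frac45>3$, each variable has at most three such values. Choosing uniformly and independently among them shows that $\val(\Psi)\ge\frac23\cdot\frac19>\frac1{14}$.

The algorithm estimates the acceptance probability to within $0.02$ using $O(1)$ copies of the test. It outputs $1/14$ if the estimate is at least $0.925$, and $1/15$ otherwise. When the estimate is accurate, the output is at most $\val(\Psi)$, and it equals $1/15$ only if $\val(\Psi)<1-\eps_0$. So $\alpha(\F)\ge\frac1{15(1-\eps_0)}>\frac1{15}$.
\end{proof}

\section{Conclusion}
For approximating a finite CSP in one pass, $o(\sqrt n)$ bits are no more useful than $O(\log n)$ bits, and forward sampling attains the optimal ratio up to any $\eps>0$. The constants in our algorithm are very large. Moreover, unlike the sketching criterion of~\cite{CGSV24}, our criterion does not come with a decision procedure, and we leave open whether $\alpha(\F)$ is computable from $\F$. It would also be interesting to know whether streaming can beat sketching for a family $\F_f$ given by a single Boolean predicate without transitive symmetry.

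\end{document}
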